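\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=1in,right=1in,top=1.1in,bottom=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\1}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Simultaneous quadratic residues]{A probabilistic approach to the least proportion of simultaneous quadratic residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\delta_k$ be the least asymptotic proportion of integers $n\le x$ at which $k$ completely multiplicative functions with values $\pm1$ all equal $1$. Equivalently, $\delta_k$ is the least proportion of squares modulo a product of $k$ distinct primes. Soundararajan and Vargas asked for good lower bounds on $\delta_k$. We prove that $2^{-k}e^{-C\sqrt k}\le\delta_k\le2^{-k}$, so that $\delta_k^{1/k}\to1/2$. We also obtain (i) a bound uniform in $k$ and $x$, (ii) a version for multiplicative functions with values in $[-1,1]$, and (iii) a polynomial lower bound for the density of the kernel of a completely additive function with values in a finite abelian group of bounded exponent. The proof combines the Poisson representation of the harmonic distribution with an entropy argument.
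\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Let $f_1,\dots,f_k:\N\to\{-1,1\}$ be completely multiplicative. This paper asks how rarely these functions can all take the value $1$. The relevant constant is
\begin{equation}\label{eq:delta}
\delta_k:=\liminf_{x\to\infty}\ \min_{f_1,\dots,f_k}\ \frac1x\,\big|\{n\le x\ ;\ f_1(n)=\dots=f_k(n)=1\}\big|.
\end{equation}
The functions are allowed to depend on $x$, and this is the source of the difficulty. The basic examples are the Legendre symbols modulo $k$ primes larger than $x$.

Choosing the values at the primes at random gives the proportion $2^{-k}$. Already for $k=1$, a careful choice at the large primes gives much less. We show that such choices cannot change the exponential rate: they gain a factor of at most $e^{O(\sqrt k)}$.

We first review the earlier work and explain the method. The results are stated in Section~\ref{sec:main}.

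\subsection{The case of one function}\

\noindent\textit{Quadratic residues}\\
Heath-Brown conjectured that $\delta_1>0$, and Hall \cite{Hall} proved it. Granville and Soundararajan \cite[Theorem~1]{GS} then found the exact value
\[
\delta_1=1-\log(1+\sqrt e)+2\int_1^{\sqrt e}\frac{\log t}{t+1}\,dt=0.1715\ldots,
\]
confirming a conjecture of Hall and Montgomery. The extremal function equals $1$ at the primes up to $x^{1/(1+\sqrt e)}$ and $-1$ at the larger ones.

\medskip
\noindent\textit{Higher power residues}\\
For each fixed $m$, it is shown in \cite[Theorem~2]{GS} that the proportion of $m$-th power residues up to $x$ modulo a prime is bounded away from zero as $x\to\infty$. The proof relies on a sieve bound of Hildebrand \cite{Hil}. The same theorem shows that the proportion can be as small as $m^{-m+o(m)}$. So a subgroup of index $m$ may contain far fewer than $x/m$ of the integers up to $x$.

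\subsection{The case of several functions}\

\noindent\textit{The question of Soundararajan and Vargas}\\
The constants \eqref{eq:delta} are considered by Soundararajan and Vargas \cite{SV}. They report a numerical example giving $\delta_2\le0.068921\ldots$, and ask for good lower bounds on $\delta_k$. Here the index is $m=2^k$, so the analogy with power residues would allow doubly exponential decay in $k$. We know of no earlier lower bound of exponential order.

One can expand $\prod_i(1+f_i(n))$ and apply the result for one function to each term. This gives only $2^k\delta_k\ge1-(2^k-1)(1-2\delta_1)$, which is negative for $k\ge2$.

\medskip
\noindent\textit{Logarithmic averages}\\
With the weight $1/n$ the problem is easy. A completely multiplicative $f:\N\to\{-1,1\}$ satisfies $\sum_{d\mid n}f(d)\ge0$, and hence $\sum_{n\le x}f(n)/n\ge-1$. The same expansion now shows that the logarithmic proportion is at least $2^{-k}-o(1)$; compare \cite[Corollary~4]{GS}. This controls an average over many scales, and gives no bound at a prescribed $x$.

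\medskip
\noindent\textit{From the harmonic to the uniform distribution}\\
Our starting point is the method of Chen, Jaramillo and Yang \cite{CJY} for the Erd\H{o}s--Kac theorem. The prime exponents of a harmonically distributed integer are independent geometric variables, conditioned on an event of probability bounded below. These variables can be built from a Poisson process. Multiplying the harmonic integer by one random prime then produces an almost uniform integer. The last step goes back to Arratia \cite{Arr} and was refined by Haddad and Koukoulopoulos \cite{HK}.

Call $(f_1(n),\dots,f_k(n))$ the \emph{label} of $n$ and $\log n$ its \emph{size}. The Poisson process splits into two independent halves with the same law. Their labels agree with probability at least $2^{-k}$, and when they do, the product has trivial label. It remains to bring the size to $\log x$. An extra prime, as in \cite{CJY}, would do this but would change the label. The square of a prime would preserve the label, but integers with a large square factor are too rare to be of use.

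\medskip
\noindent\textit{Absorption of a prime}\\
The new ingredient is a way to obtain the effect of a squared prime without using one. Take a product of random primes, one from each of about $\sqrt k$ scales, and add them from the smallest to the largest. The joint entropy of size and label grows by only $O(k)$ in total, so at some scale it grows by $O(\sqrt k)$. At that scale, the size and label of the new prime can be prescribed at a cost of $e^{-O(\sqrt k)}$ in density, because smaller primes can account for the difference. We prescribe the same values in two independent products. The two labels cancel and the two sizes add.

Monotonicity of entropy under convolution is classical \cite{KV}, and the choice of a scale by pigeonholing is in the spirit of Tao's entropy decrement argument \cite{Tao16}. We also use conditionally independent copies, as in \cite{Tao10}.

\medskip
Throughout, $p$ denotes a prime. A map $\psi$ from $\N$ to an abelian group is \emph{completely additive} if $\psi(mn)=\psi(m)+\psi(n)$ for all $m,n$.

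\section{Main Results}\label{sec:main}

\begin{theorem}\label{thm:main}
There are absolute constants $C$ and $x_0$ with the following property. For all $k\ge1$, all $x\ge x_0$ and all completely multiplicative $f_1,\dots,f_k:\N\to\{-1,1\}$,
\begin{equation}\label{eq:main}
\frac1x\,\big|\{n\le x\ ;\ f_1(n)=\dots=f_k(n)=1\}\big|\ge2^{-k}\exp\Big(-C\sqrt k-\frac{Ck}{\log\log x}\Big).
\end{equation}
Moreover,
\begin{equation}\label{eq:twosided}
2^{-k}e^{-C\sqrt k}\le\delta_k\le2^{-k}.
\end{equation}
In particular, $\delta_k^{1/k}\to1/2$ as $k\to\infty$.
\end{theorem}

When $x$ is large in terms of $k$, one may restrict to squarefree integers. This removes the need for complete multiplicativity.

\begin{theorem}\label{thm:real}
There is an absolute constant $C$ such that, for all $k\ge1$, all $x\ge x_0(k)$ and all multiplicative $f_1,\dots,f_k:\N\to[-1,1]$,
\[
\frac1x\sum_{\substack{n\le x\\ n\ \mathrm{squarefree}}}\ \prod_{i=1}^k\big(1+f_i(n)\big)\ge e^{-C\sqrt k}.
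\]
\end{theorem}

Both theorems come from the case $q=2$ of the following result.

\begin{theorem}\label{thm:group}
Let $q\ge2$ be an integer. There is a constant $C_q$ with the following property. Let $G$ be a finite abelian group with $qG=\{0\}$, and let $\psi:\N\to G$ be completely additive. If $J\ge2$ is an integer and $\log x\ge(100q)^{2J}$, then
\begin{equation}\label{eq:group}
\frac1x\,\big|\{n\le x\ ;\ \psi(n)=0\}\big|\ge|G|^{1-q}\exp\Big(-C_q\Big(J+\frac{\log|G|}{J}\Big)\Big).
\end{equation}
The bound still holds if we count only those $n$ that are not divisible by $p^q$ for any $p\le y$, where $\log y=(\log x)/(100(100q)^{J})$.
\end{theorem}

\begin{corollary}\label{cor:residues}
Let $q\ge2$, $k\ge1$ and $x\ge x_0(k,q)$. For every product $N$ of $k$ distinct primes, at least
\[
q^{-(q-1)k}\,e^{-O_q(\sqrt k)}\,x
\]
integers $n\le x$ are $q$-th powers modulo $N$. For $q=2$, the least proportion over all such $N$ has lower limit $\delta_k$ as $x\to\infty$.
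\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} determines the exponential rate of $\delta_k$, but not $\delta_k$ up to a constant factor. We show in Section~\ref{sec:deduce} that $2^k\delta_k$ is non-increasing, and we do not know whether its limit is positive. Our constants are too large to give a useful numerical bound for $\delta_2$, which is also asked for in \cite{SV}. For $q\ge3$ we do not claim that the exponent $1-q$ in \eqref{eq:group} is optimal.
\end{remark}

Section~\ref{sec:aux} contains the estimates for primes, the Poisson splitting, the absorption lemma and the comparison with the uniform distribution. Theorem~\ref{thm:group} is proved in Section~\ref{sec:proof}, and the other statements are deduced in Section~\ref{sec:deduce}.

\section{Auxiliary results}\label{sec:aux}

In this section and the next, $q,G,\psi,J$ and $x$ are as in Theorem~\ref{thm:group}, and implied constants depend only on $q$. Put
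\begin{equation}\label{eq:parameters}
L:=\log x,\qquad B:=100q,\qquad\varepsilon:=\frac1{3qJ},\qquad w_i:=LB^{-i}\quad(1\le i\le J).
\end{equation}
Thus $\log y=w_J/100$. The hypothesis $L\ge B^{2J}$ gives $w_J\ge B^J\ge100qJ>2/\varepsilon$.

We work in the group $\Gamma:=\R\times G$, with the product of Lebesgue measure and counting measure. For $(t,g)\in\Gamma$, we call $t$ the size and $g$ the label. Since $qG=\{0\}$,
\begin{equation}\label{eq:torsion}
q\cdot(t,g)=(qt,0).
\end{equation}

\subsection{Estimates for primes}
We use the following bounds of Rosser and Schoenfeld \cite[Theorem~6 and its Corollary]{RS}, in which $c_0$ is a constant:
\begin{equation}\label{eq:RS}
\sum_{p\le t}\frac{\log p}p<\log t\quad(t>1),\qquad
\Big|\sum_{p\le t}\frac{\log p}p-\log t-c_0\Big|<\frac1{2\log t}\quad(t\ge319).
\end{equation}
Since $2/\varepsilon\ge24>\log319$, the second bound implies
\begin{equation}\label{eq:short}
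W(s):=\sum_{s<\log p\le s+\varepsilon}\frac{\log p}p\ge\varepsilon-\frac1s\ge\frac\varepsilon2\qquad(s\ge2/\varepsilon).
\end{equation}
We also need the elementary inequality
\begin{equation}\label{eq:V}
V(y):=\prod_{p\le y}\Big(1-\frac1p\Big)\le\Big(\sum_{n\le y}\frac1n\Big)^{-1}\le\frac1{\log y}.
\end{equation}

\subsection{Splitting the harmonic weight}
Let $(\xi_p)_{p\le y}$ be independent, with $\Pb[\xi_p=l]=(1-p^{-1})p^{-l}$ for $l\ge0$. The product $\prod_{p\le y}p^{\xi_p}$ takes each $y$-smooth value $m$ with probability $V(y)/m$. This identity, and the Poisson representation of the $\xi_p$, are the two facts that we take from \cite[Sections~3.5 and~3.6]{CJY}.

Let $\eta_j(p,l)$, for $1\le j\le q$, $p\le y$ and $l\ge1$, be independent Poisson variables with means $1/(qlp^l)$. Define
\[
D_j:=\prod_{p\le y}\prod_{l\ge1}p^{\,l\eta_j(p,l)}.
\]
The sum of the means is finite, so $D_1,\dots,D_q$ are i.i.d.\ random integers. Let $D^*$ be the product $D_1\cdots D_q$ divided by the largest $q$-th power dividing it. Then
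\begin{equation}\label{eq:Dstar}
0\le\log D^*\le\sum_{j=1}^q\log D_j,\qquad\psi(D^*)=\sum_{j=1}^q\psi(D_j).
\end{equation}

\begin{lemma}\label{lem:split}
For every $m\in\N$ and $1\le j\le q$,
\[
\Pb[D^*=m]\le\frac2{m\log y},\qquad\Pb[\log D_j>w_J]\le\frac1{50q}.
\]
\end{lemma}

\begin{proof}
The exponents of the different primes in $D_1\cdots D_q$ are independent. The exponent of $p$ has generating function
\[
\exp\Big(\sum_{l\ge1}\frac{z^l-1}{lp^l}\Big)=\frac{1-1/p}{1-z/p},
\]
so it has the law of $\xi_p$. Its remainder modulo $q$ equals $l\in\{0,\dots,q-1\}$ with probability $(1-p^{-1})p^{-l}/(1-p^{-q})$. Hence $\Pb[D^*=m]\le\zeta(q)V(y)/m$, and the first claim follows from \eqref{eq:V}.

By \eqref{eq:RS},
\[
\E[\log D_j]=\frac1q\sum_{p\le y}\frac{\log p}{p-1}\le\frac{2\log y}q=\frac{w_J}{50q}.
\]
Markov's inequality gives the second claim.
\end{proof}

\subsection{Marked primes}
Let $I\subset[2/\varepsilon,\infty)$ be a bounded interval of positive length $|I|$. Choose $S$ uniformly in $I$. Given $S$, choose a prime $P$ satisfying
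\begin{equation}\label{eq:jitter}
S<\log P\le S+\varepsilon,
\end{equation}
with probability proportional to $(\log P)/P$. We call $P$ a \emph{marked prime with window} $I$, and we call $(S,\psi(P))\in\Gamma$ its \emph{mark}. The mark has a density on $\Gamma$ bounded by $1/|I|$.

A given prime $p$ can be selected only when $S$ lies in an interval of length $\varepsilon$. By \eqref{eq:short}, therefore,
\begin{equation}\label{eq:primeprob}
\Pb[P=p]\le\frac{\varepsilon}{|I|}\cdot\frac{(\log p)/p}{\varepsilon/2}=\frac{2\log p}{|I|\,p}.
\end{equation}

\subsection{The absorption lemma}
For $1\le i\le J$, let $\alpha_i$ be the density of the mark of a prime with window $I_i:=[w_i,2w_i]$. Put
\[
F_i:=\alpha_i*\alpha_{i+1}*\dots*\alpha_J,\qquad
M:=100q\Big(1+\frac{\log(3|G|B^{J-1})}{J-1}\Big).
\]
Note that
\begin{equation}\label{eq:M}
M=O\Big(1+\frac{\log|G|}J\Big).
\end{equation}

\begin{lemma}\label{lem:absorb}
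There is $d\in\{1,\dots,J-1\}$ such that, if $R$ and $Y$ are independent with densities $F_{d+1}$ and $\alpha_d$, then
\[
\Pb\big[F_d(R+Y)<e^{-M}F_{d+1}(R)\big]\le\frac1{100q}.
\]
\end{lemma}

\begin{proof}
Let $Y_1,\dots,Y_J$ be independent with densities $\alpha_1,\dots,\alpha_J$. Then $X_i:=Y_i+\dots+Y_J$ has density $F_i$. Each $F_i$ is bounded by $1/w_J$ and vanishes outside $[0,3w_1]\times G$. In particular, $\log F_i(X_i)$ is integrable. Define
\[
\Delta_i:=\log F_{i+1}(X_{i+1})-\log F_i(X_i)\qquad(1\le i\le J-1).
\]
We have $\E[1/F_1(X_1)]\le3w_1|G|$. By telescoping and Jensen's inequality,
\[
\sum_{i=1}^{J-1}\E[\Delta_i]=\E[\log F_J(X_J)]+\E\Big[\log\frac1{F_1(X_1)}\Big]\le\log\frac{3w_1|G|}{w_J}=\log(3|G|B^{J-1}).
\]
Choose $d$ such that $\E[\Delta_d]\le\log(3|G|B^{J-1})/(J-1)$.

Since $X_d=X_{d+1}+Y_d$, with independent summands,
\[
\E[e^{-\Delta_d}]=\E\Big[\int_{\{F_{d+1}>0\}}F_d(r+Y_d)\,dr\Big]\le1.
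\]
The negative part of $\Delta_d$ is at most $e^{-\Delta_d}$, so its mean is at most $1$. It follows that $\E[\max(\Delta_d,0)]\le M/(100q)$. Markov's inequality gives $\Pb[\Delta_d>M]\le1/(100q)$, as claimed.
\end{proof}

\subsection{Comparison with the uniform distribution}\label{sec:model}
Fix $d$ as in Lemma~\ref{lem:absorb}, and set
\begin{equation}\label{eq:top}
w:=w_d,\qquad a:=\frac Lq-3w,\qquad I_0:=[a,a+w_J].
\end{equation}
Since $L/q=100w_1$, we have $a\ge97w_1$. Independently of one another and of $D_1,\dots,D_q$, choose
\begin{itemize}
\item $q$ marked primes with window $I_0$;
\item $2q$ marked primes with window $I_i$, for each $i=d,\dots,J$.
\end{itemize}
Let $K$ be the product of $D^*$ and all these primes. Let $\Sigma\in\Gamma$ be the sum of $(\log D^*,\psi(D^*))$ and all their marks. Finally, put
\[
\Lambda:=[L-2,L-1]\times\{0\}\subset\Gamma.
\]

\begin{lemma}\label{lem:compare}
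Let $\mathcal N$ be the set of $n\le x$ with $\psi(n)=0$ that are not divisible by $p^q$ for any $p\le y$. Then
\[
|\mathcal N|\ge e^{-O(J)}\,xL\,\Pb[\Sigma\in\Lambda].
\]
\end{lemma}

\begin{proof}
There are at most $3qJ=1/\varepsilon$ marked primes, and all of them exceed $y$. By \eqref{eq:jitter}, $\log K$ exceeds the size of $\Sigma$ by an amount between $0$ and $1$. Also, $\psi(K)$ is the label of $\Sigma$. Hence
\begin{equation}\label{eq:inclusion}
\Sigma\in\Lambda\quad\Longrightarrow\quad K\in\mathcal N\ \text{ and }\ K\ge x/e^2.
\end{equation}

Primes from different windows lie in disjoint ranges. The value of $K$ therefore determines $D^*$ and the multiset of primes chosen from each window. So each value of $K$ comes from at most $q!\,((2q)!)^J$ choices of $D^*$ and the ordered list of primes.

By \eqref{eq:primeprob}, a marked prime with window $I_i$, $i\ge1$, equals $p$ with probability at most $6/p$. For the window $I_0$ the bound is $2L/(w_Jp)=2B^J/p$. Together with Lemma~\ref{lem:split}, this shows that for $m\ge x/e^2$,
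\[
\Pb[K=m]\le q!\,((2q)!)^J\,6^{2qJ}\,(2B^J)^q\,\frac2{m\log y}\le\frac{e^{O(J)}}{xL},
\]
because $\log y=L/(100B^J)$. Summing over $m\in\mathcal N$ with $m\ge x/e^2$ and using \eqref{eq:inclusion} proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:group}}\label{sec:proof}

We will prove that
\begin{equation}\label{eq:goal}
\Pb[\Sigma\in\Lambda]\ge\frac{e^{-2qM}\,(2|G|)^{1-q}}{10qw}.
\end{equation}
Since $w\le L$, the theorem then follows from Lemma~\ref{lem:compare} and \eqref{eq:M}.

Call a pair $(r,v)\in\Gamma^2$ \emph{good} if $F_d(r+v)\ge e^{-M}F_{d+1}(r)$. Let $Y=(S,\cdot\,)$ and $Y'=(S',\cdot\,)$ be independent, with density $\alpha_d$, and independent of all other variables. Their sizes $S$ and $S'$ are uniform on $[w,2w]$. Set
\[
b(r):=\Pb[(r,Y)\text{ is not good}].
\]
By Lemma~\ref{lem:absorb},
\begin{equation}\label{eq:b}
\int_\Gamma b(r)F_{d+1}(r)\,dr\le\frac1{100q}.
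\end{equation}

\medskip
\noindent\textbf{Step I}\\
We begin by translating the variables that make up $\Sigma$. Let $A_1,\dots,A_q$ be the marks of the primes with window $I_0$, and put
\[
U:=(\log D^*,\psi(D^*))+A_1+\dots+A_q.
\]
Arrange the other marked primes into $2q$ groups, each containing one prime from every window $I_d,\dots,I_J$. The sums of the marks in these groups are independent, with density $F_d$. Thus
\[
\Pb[\Sigma\in\Lambda]=\E\int_{\Gamma^{2q}}\1\Big(U+\sum_{j=1}^q(z_j+z_j')\in\Lambda\Big)\prod_{j=1}^qF_d(z_j)F_d(z_j')\,dz_j\,dz_j'.
\]

Fix $v,v'\in\Gamma$, with sizes $s$ and $s'$. Substitute $z_j=r_j+v$ and $z_j'=r_j'+v'$ for every $j$. By \eqref{eq:torsion}, the argument of the indicator becomes
\[
U+\sum_{j=1}^q(r_j+r_j')+\big(q(s+s'),0\big).
\]
Restrict the integral to the region where all the pairs $(r_j,v)$ and $(r_j',v')$ are good. There the product of the densities is at least $e^{-2qM}\prod_jF_{d+1}(r_j)F_{d+1}(r_j')$. The resulting lower bound holds for all $v,v'$, so we may average it over $v=Y$ and $v'=Y'$.

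To state the outcome, let $R_1,R_1',\dots,R_q,R_q'$ be new independent variables with density $F_{d+1}$. Define the \emph{packets}
\[
\Pi_j:=(D_j,A_j,R_j,R_j')\qquad(1\le j\le q),
\]
which are i.i.d. Let $g_j\in G$ be $\psi(D_j)$ plus the label of $A_j+R_j+R_j'$. By \eqref{eq:Dstar},
\[
U+\sum_{j=1}^q(R_j+R_j')=(T,\,g_1+\dots+g_q),
\]
where $T$ is a real-valued function of the packets. Consider the event
\[
\mathcal E:=\{L-2\le T+q(S+S')\le L-1\},
\]
and let
\[
h:=\Pb\big[\mathcal E,\ \text{and all }(R_j,Y),(R_j',Y')\text{ are good}\ \big|\ \Pi_1,\dots,\Pi_q\big].
\]
We take the version of $h$ obtained by integrating over $Y$ and $Y'$. If $g_1=\dots=g_q$, then $g_1+\dots+g_q=0$. We conclude that
\begin{equation}\label{eq:step1}
\Pb[\Sigma\in\Lambda]\ge e^{-2qM}\,\E\big[h\,\1(g_1=\dots=g_q)\big].
\end{equation}

\medskip
\noindent\textbf{Step II}\\
We now bound $h$ for fixed packets satisfying
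\begin{equation}\label{eq:typical}
\max_{1\le j\le q}\log D_j\le w_J,\qquad\sum_{j=1}^q\big(b(R_j)+b(R_j')\big)\le\frac14.
\end{equation}
The size of each $R_j$ and $R_j'$ lies between $0$ and $2\sum_{i>d}w_i\le2w/(B-1)$. Also $w_J\le w/B$, since $d<J$. By \eqref{eq:Dstar} and \eqref{eq:top},
\[
0\le T-qa\le2qw_J+\frac{4qw}{B-1}\le\frac{qw}{10}.
\]
As $L=qa+3qw$, this gives $(L-T)/q\in[2.9w,3w]$. Hence $\mathcal E$ is the event that $S+S'$ belongs to a certain interval of length $1/q$ contained in $[2.5w,3.5w]$.

On $[2.5w,3.5w]$ the density of $S+S'$ is at least $1/(2w)$. So, with the packets fixed,
\[
\Pb[\mathcal E]\ge\frac1{2qw}.
\]
On the other hand, $S$ and $S'$ each have density at most $1/w$, so that
\[
\Pb[\mathcal E\mid Y]\le\frac1{qw},\qquad\Pb[\mathcal E\mid Y']\le\frac1{qw}.
\]
This is the reason for using two shifts: the constraint $\mathcal E$ leaves each of them, taken separately, spread out. The probability that $\mathcal E$ occurs and $(R_j,Y)$ is not good is therefore at most $b(R_j)/(qw)$. The same bound, with $b(R_j')$, holds for $(R_j',Y')$. By the union bound and \eqref{eq:typical},
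\begin{equation}\label{eq:step2}
h\ge\frac1{qw}\Big(\frac12-\sum_{j=1}^q\big(b(R_j)+b(R_j')\big)\Big)\ge\frac1{4qw}.
\end{equation}

\medskip
\noindent\textbf{Step III}\\
It remains to deal with the condition $g_1=\dots=g_q$. Write $\mu(g):=\Pb[g_1=g]$. Define a new law $\Qb$ for the packets as follows. First choose $g$ with law $\mu$. Then choose $\Pi_1,\dots,\Pi_q$ independently, each with the law of $\Pi_1$ conditioned on $g_1=g$. Summing over the common value of the labels gives
\begin{equation}\label{eq:Q}
\E\big[h\,\1(g_1=\dots=g_q)\big]=\E_{\Qb}\big[h\,\mu(g)^{q-1}\big].
\end{equation}

Each packet has the same marginal law under $\Qb$ as under $\Pb$. Lemma~\ref{lem:split} therefore yields
\[
\Qb\Big[\max_j\log D_j>w_J\Big]\le\frac1{50}.
\]
Similarly, \eqref{eq:b} and Markov's inequality yield
\[
\Qb\Big[\sum_{j=1}^q\big(b(R_j)+b(R_j')\big)>\frac14\Big]\le4\cdot\frac{2q}{100q}=\frac2{25}.
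\]
Finally,
\[
\Qb\Big[\mu(g)<\frac1{2|G|}\Big]=\sum_{g\,:\,\mu(g)<1/(2|G|)}\mu(g)\le\frac12.
\]
These three bounds add up to $3/5$. So with $\Qb$-probability at least $2/5$, both \eqref{eq:typical} and $\mu(g)\ge1/(2|G|)$ hold. By \eqref{eq:step2},
\[
\E_{\Qb}\big[h\,\mu(g)^{q-1}\big]\ge\frac25\cdot\frac{(2|G|)^{1-q}}{4qw}.
\]
Combining this with \eqref{eq:step1} and \eqref{eq:Q} gives \eqref{eq:goal}. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:real} and Corollary \ref{cor:residues}}\label{sec:deduce}

\subsection{Proof of Theorem \ref{thm:main}}
Identify $\{-1,1\}^k$ with $G=(\mathbb Z/2\mathbb Z)^k$. Then $\psi:=(f_1,\dots,f_k)$ is completely additive. Apply Theorem~\ref{thm:group} with $q=2$ and
\[
J:=\min\Big(\lceil\sqrt k\,\rceil+1,\ \Big\lfloor\frac{\log\log x}{2\log200}\Big\rfloor\Big).
\]
For $x\ge x_0:=\exp(200^4)$, we have $J\ge2$ and $\log x\ge200^{2J}$. Moreover $J\le3\sqrt k$ and $k/J=O(\sqrt k+k/\log\log x)$. This proves \eqref{eq:main}. Letting $x\to\infty$ gives the lower bound in \eqref{eq:twosided}.

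For the upper bound, fix $f_1,\dots,f_k$, and suppose that they all equal $1$ at exactly $Z$ integers up to $x$. Let $f_{k+1}$ be completely multiplicative, with independent uniform signs at the primes. If $n$ is not a square, then $f_{k+1}(n)=1$ with probability $1/2$. Hence some choice of $f_{k+1}$ equals $1$ at no more than $Z/2+\sqrt x$ of those $Z$ integers. It follows that $\delta_{k+1}\le\delta_k/2$ for all $k\ge0$, where $\delta_0:=1$. Thus $2^k\delta_k$ is non-increasing and at most $1$. \qed

\subsection{Proof of Theorem \ref{thm:real}}
Suppose first that the $f_i$ are completely multiplicative with values $\pm1$. Apply the last assertion of Theorem~\ref{thm:group}, with $q=2$ and $J=\lceil\sqrt k\,\rceil+1$. It provides at least $2^{-k}e^{-O(\sqrt k)}x$ integers $n\le x$ with $f_1(n)=\dots=f_k(n)=1$ that are not divisible by $p^2$ for any $p\le y$.

At most $\sum_{p>y}x/p^2\le x/(y-1)$ of these integers fail to be squarefree. For fixed $k$, we have $y\to\infty$ as $x\to\infty$. So at least half of them are squarefree once $x\ge x_0(k)$, where $x_0(k)$ does not depend on the functions. Each such $n$ contributes $2^k$ to the sum, and the other terms are non-negative. This proves the theorem in this case.

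In general, choose independent signs $\tilde f_i(p)$ with means $f_i(p)$, and extend each $\tilde f_i$ completely multiplicatively. For squarefree $n$, independence gives
\[
\E\Big[\prod_{i=1}^k\big(1+\tilde f_i(n)\big)\Big]=\prod_{i=1}^k\big(1+f_i(n)\big).
\]
Apply the first case to $\tilde f_1,\dots,\tilde f_k$ and take expectations. \qed

\subsection{Proof of Corollary \ref{cor:residues}}
Write $N=\ell_1\cdots\ell_k$. The quotient of $(\mathbb Z/\ell_i\mathbb Z)^\times$ by its $q$-th powers is cyclic of order dividing $q$, so it embeds in $\mathbb Z/q\mathbb Z$. Let $\psi_i(p)\in\mathbb Z/q\mathbb Z$ be the image of $p$ when $p\ne\ell_i$, put $\psi_i(\ell_i):=0$, and extend $\psi_i$ completely additively.

If $\psi_i(n)=0$, then either $\ell_i\mid n$ or $n$ is a non-zero $q$-th power modulo $\ell_i$. In both cases $n$ is a $q$-th power modulo $\ell_i$. By the Chinese remainder theorem, every zero of $\psi:=(\psi_1,\dots,\psi_k)$ is a $q$-th power modulo $N$. Theorem~\ref{thm:group}, with $G=(\mathbb Z/q\mathbb Z)^k$ and $J=\lceil\sqrt k\,\rceil+1$, gives the stated bound.

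For $q=2$, the same construction shows that the least proportion of squares is at least the minimum in \eqref{eq:delta}. Conversely, let $x$ and $f_1,\dots,f_k$ be given. By quadratic reciprocity and Dirichlet's theorem, there are distinct odd primes $\ell_1,\dots,\ell_k>x$ such that $\big(\frac p{\ell_i}\big)=f_i(p)$ for all $p\le x$ and all $i$. An integer $n\le x$ is then a square modulo $\ell_1\cdots\ell_k$ exactly when $f_1(n)=\dots=f_k(n)=1$. The two minima therefore coincide for every $x$. \qed

\end{document}
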